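\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[breaklinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{quest}[theo]{Question}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\bangle}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\big[\, #1\,\big]_R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Stable anisotropic minimal hypersurfaces]{Flatness and volume growth of stable anisotropic minimal hypersurfaces in $\RR^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

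\begin{abstract}
We prove that a complete, two-sided, stable anisotropic minimal hypersurface in $\RR^4$ is a hyperplane if the ellipticity ratio $\Lambda$ of the integrand is at most $3/2$. No bound on third derivatives of the integrand is needed. Such a hypersurface is properly embedded if $\Lambda<2$. It has cubic volume growth if $\Lambda\le3$, or if $\Lambda<6$ and its topology is finite. For every $\Lambda>9$ we give a stable immersion of $\RR^3$ with at least quartic growth, which answers a question of Chodosh and Li in the negative. We also prove flatness up to $\RR^7$ for integrands that are $C^2$-close to area.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi:\RR^{n+1}\setminus\{0\}\to(0,\infty)$ be $1$-homogeneous and of class $C^3$. To a smooth, connected, two-sided immersion $M^n\to\RR^{n+1}$ with unit normal $\nu$ one associates the anisotropic area $\int_M\Phi(\nu)\,d\mu$. We call $M$ \emph{$\Phi$-stable} if the first variation vanishes and the second variation is nonnegative, for all variations compactly supported in the interior. We say that $\Phi$ is \emph{$\Lambda$-pinched} if
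\[
|v|^2\le D^2\Phi(\nu)(v,v)\le\Lambda|v|^2\qquad\text{for all }\nu\in S^n,\ v\perp\nu .
\]
Chodosh and Li \cite{CL} raised the following two questions for elliptic integrands.

\begin{quest}\label{q:flat}
Must a complete $\Phi$-stable immersion be a hyperplane?
\end{quest}

\begin{quest}\label{q:vol}
Must its intrinsic balls satisfy $|B_M(p,\rho)|\le C\rho^n$?
\end{quest}

For the area integrand, Question \ref{q:flat} has a positive answer when $n=2$ \cite{dCP,FCS,Pog}, $n=3$ \cite{CL:R4}, $n=4$ \cite{CLMS}, $n=5$ \cite{Mazet} and, by a recent preprint of Hong--Li--Wang \cite{HLW:R7}, when $n=6$. For general integrands there are non-flat minimizers already in $\RR^4$ \cite{Morgan,MY}.

The main theorem of \cite{CL} treats complete, simply connected, $\Phi$-stable $M^3\to\RR^4$ with $\Lambda=\sqrt2$. It asserts that $M$ has cubic volume growth, and that on each component of a geodesic sphere the Euclidean distance to the center varies by a bounded factor. Flatness is deduced from Winklmann's estimates \cite{Wink} when $\Phi$ is $C^4$-close to area, and it is remarked there that an unquantified $C^{2,\alpha}$-closeness is enough. Li and Xia \cite{LX} proved Euclidean volume growth in $\RR^5$ for $\Lambda=1.15$ and in $\RR^6$ for $\Lambda=1.001$, with flatness again under $C^4$-closeness.

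\subsection{Main results}
Our first result shows that every hypersurface covered by the main theorem of \cite{CL} is flat.

\begin{theo}\label{t:flat}
If $\Phi$ is $\frac32$-pinched, then every complete $\Phi$-stable immersion $M^3\to\RR^4$ is a hyperplane.
\end{theo}

The two conclusions of that theorem hold in larger ranges. Write $b_1(M)$ for the first Betti number, $E$ for the number of ends, and $x$ for the position vector.

\begin{theo}\label{t:global}
Let $\Phi$ be $\Lambda$-pinched and let $M^3\to\RR^4$ be complete and $\Phi$-stable. There are explicit constants $V_0,Q$, depending only on $\Lambda$, such that:
\begin{enumerate}[label=(\roman*)]
\item If $\Lambda<6$, then $|B_M(p,\rho)|\le V_0\,(b_1(M)+E)\,\rho^3$ for all $p\in M$, $\rho>0$.
\item If $\Lambda\le3$, then $E=1$ and $|B_M(p,\rho)|\le V_0\rho^3$, whatever the topology of $M$.
\item If $\Lambda<2$, then $d_M(p,q)\le Q\,|x(p)-x(q)|$ for all $p,q\in M$. In particular, $M$ is properly embedded and has extrinsic cubic volume growth.
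\end{enumerate}
\end{theo}

The interior estimate of \cite{CL} likewise extends from $\Lambda=\sqrt2$ to $\Lambda<6$.

\begin{theo}\label{t:local}
Let $\Phi$ be $\Lambda$-pinched with $\Lambda<6$. Let $M^3$ be a compact $\Phi$-stable immersion into the closed unit ball of $\RR^4$, with $E$ boundary components, all mapped into the unit sphere. Then each component of $\{|x|<\rho_0\}\subset M$ has volume at most $V_1(b_1(M)+E)$, where $\rho_0,V_1>0$ depend only on $\Lambda$.
\end{theo}

\begin{rema}\label{r:const}
With $L=5\pi/\sqrt{6-\Lambda}$, one may take
\[
V_1=\frac{64\pi(1+\pi\Lambda)}{3(8-\Lambda)},\qquad V_0=e^{3L}V_1,\qquad \rho_0=e^{-L},\qquad Q=\frac{400}{(1-\sqrt{\Lambda/2})^2}.
\]
\end{rema}

Some pinching is necessary. Question \ref{q:vol} has a negative answer in general, and the number $6$ in Theorem \ref{t:global}(i) cannot be replaced by any number larger than $9$.

\begin{theo}\label{t:example}
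For every $\Lambda>9$ there are a smooth, even, $\Lambda$-pinched integrand $\Phi$ and a complete $\Phi$-stable immersion $M\to\RR^4$, with $M$ diffeomorphic to $\RR^3$, such that $|B_M(p,\rho)|\ge c\rho^4$ for some $p\in M$, some $c>0$ and all large $\rho$.
\end{theo}

In other dimensions we remove the hypotheses on higher derivatives of $\Phi$, though without an explicit constant.

\begin{theo}\label{t:high}
For $2\le n\le6$ there is $\eps_n>0$ such that, if $\Phi$ is $(1+\eps_n)$-pinched, every complete $\Phi$-stable immersion $M^n\to\RR^{n+1}$ is a hyperplane.
\end{theo}

After multiplying $\Phi$ by a constant, this applies to all integrands sufficiently $C^2$-close to area. Theorem \ref{t:high} is deduced from the stable Bernstein theorem for area, so the case $n=6$ depends on \cite{HLW:R7}. The other results do not use that theorem. We do not determine the optimal pinching constants. In particular, flatness in $\RR^4$ for $\frac32<\Lambda\le9$, and cubic growth for $3<\Lambda<6$ when the topology is infinite, are left open.

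\subsection{Related work}
In $\RR^3$, flatness for integrands near area is due to Lin \cite{Lin}; see \cite{DHW} for the role of the ratio $8$ in his argument. Chen and Lan \cite{ChenLan} proved the analogue of Theorem \ref{t:high} for entire graphs with $n\le7$. One-endedness was known in $\RR^4$ for $\Lambda=\sqrt2$ \cite{CL}; see \cite{LX,Pont} for higher dimensions. For \emph{minimal} hypersurfaces in $\RR^4$ with $-\Delta-\delta|A|^2\ge0$, cubic growth and flatness are known when $\delta>\frac13$ \cite{HLW,CW,CMMR,Ran}. Those flatness proofs rest on Simons' identity, whose anisotropic form involves higher derivatives of $\Phi$. The proof of Theorem \ref{t:flat} never differentiates $A$.

Theorems \ref{t:global}(i) and \ref{t:local} follow the scheme of \cite{CL}, which combines the Gulliver--Lawson conformal change \cite{GL} with Gromov's $\mu$-bubbles \cite{Gromov}. We raise the weight to a power, as in \cite{HLW,Mazet}. The threshold $6$ is the one in the spectral band inequality of \cite{HKKZ}. The second variation of weighted length is a standard tool \cite{ShenYe}, and was applied to ends in \cite{CMMR,HW}. Lemma \ref{l:curve} is a quantitative version of an injectivity criterion of Chuaqui and Gevirtz \cite{CG}. Testing stability with functions of $\nu$ goes back to Schoen (see \cite{SS}, and \cite{Allard} for elliptic integrands), and the De Giorgi iteration for the tilt is modeled on \cite{Bel}. The example in Theorem \ref{t:example} is the universal cover of an $O(2)\times O(2)$-invariant hypersurface of the kind constructed by Mooney and Yang \cite{MY}. What we add is the pinching constant and the observation that the cover grows too fast.

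\subsection{Notation}
\begin{itemize}
\item $g,\nabla,\Delta,\mu$ are the induced metric, connection, Laplacian and measure. Complete immersions have no boundary.
\item $S=\nabla\nu$ is the shape operator, $A$ the second fundamental form, $A^\circ$ its trace-free part, and $H=\tr S$. Thus $\Delta x=-H\nu$.
\item $a^T$ is the tangential part of a vector $a$.
\item $r=|x|$ and $\sigma=x\cdot\nu/r$, so that $|\nabla r|^2=1-\sigma^2$.
\item $\Psi$ is $D^2\Phi(\nu)$, viewed as an endomorphism of $TM$, and $V=\tr(\Psi S^2)$.
\end{itemize}

\subsection{Organization of the paper}
Section \ref{s:model} shows the flatness mechanism on a minimal cone, and Section \ref{s:prelim} collects basic facts. Theorems \ref{t:global} and \ref{t:local} are proved in Sections \ref{s:end}--\ref{s:chord}, and Theorem \ref{t:flat} in Sections \ref{s:gap} and \ref{s:flat}. Sections \ref{s:high} and \ref{s:example} prove Theorems \ref{t:high} and \ref{t:example}. Appendix \ref{app} contains the pointwise algebra.

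\section{The model case of a minimal cone in $\RR^4$}\label{s:model}

This section is only motivation. Let $\Sigma\subset S^3$ be the link of a stable minimal cone, so that $\int_\Sigma|\nabla f|^2-|A|^2f^2+\frac14f^2\ge0$. Let $a$ be the mean of $\nu$ over $\Sigma$, and take $f=1-\nu\cdot a=\nu\cdot(\nu-a)$. Since $\Delta\nu=-|A|^2\nu$, we find
\[
\int_\Sigma|A|^2\le\frac14\int_\Sigma(1-\nu\cdot a)^2\le\frac14\int_\Sigma|\nu-a|^2\le\frac1{4\lambda_1(\Sigma)}\int_\Sigma|A|^2 .
\]
So the cone is flat as soon as $\lambda_1(\Sigma)>\frac14$.

A $\Phi$-stable hypersurface need not be asymptotic to a cone, so we let $a$ depend on $r$. A conservation law allows this without any term involving $a'$ (Lemma \ref{l:stab}). The eigenvalue bound is replaced by a spectral gap for the stereographic image of $M$ in $S^4$ (Proposition \ref{p:gap}). Both steps require properness and extrinsic volume growth, which is why Theorem \ref{t:global} comes first.

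\section{Preliminaries on pinched integrands}\label{s:prelim}

From now on $\Phi$ is $\Lambda$-pinched and $M$ is $\Phi$-stable. Except in Section \ref{s:high}, $n=3$.

\subsection{The variational formulas}
By \cite[Appendix A]{CL}, $\Phi$-stability means that $\tr(\Psi S)=0$ and
\[
\cQ(f):=\int_M\bangle{\Psi\nabla f,\nabla f}-Vf^2\ge0
\]
for Lipschitz $f$ compactly supported in the interior. Let $\cL=\Div(\Psi\nabla\,\cdot\,)+V$. Translations and dilations preserve stationarity, so
\begin{equation}\label{e:jacobi}
\cL\nu=0,\qquad \cL(x\cdot\nu)=0 .
\end{equation}
We use the following fact from \cite{FCS}. On a connected noncompact manifold without boundary, the operator $-\cL$, or $-\Delta-W$ with $W$ locally Lipschitz, is nonnegative if and only if it annihilates a positive function. In particular, stability passes to covers.

Since $\Id\le\Psi\le\Lambda\Id$, we have $V\ge|A|^2$ and
\begin{equation}\label{e:stab}
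\int_M|A|^2f^2\le\int_MVf^2\le\Lambda\int_M|\nabla f|^2 .
\end{equation}
Applying Cauchy--Schwarz to $H=-\tr((\Psi-\Id)S)$ gives
\begin{equation}\label{e:H}
H^2\le n(\Lambda-1)(V-|A|^2)\le n(\Lambda-1)^2|A|^2 .
\end{equation}
The next lemma is proved in Appendix \ref{app}.

\begin{lemm}\label{l:ric}
At every point of $M^3$:
\begin{enumerate}[label=(\alph*)]
\item $\Ric\ge-\frac23Vg$. If $A\ne0$ and equality holds in some direction, then $\Psi=\Id$.
\item $\Ric(T,T)+|A|^2\ge\frac12A(T,T)^2$ for every unit vector $T$.
\end{enumerate}
\end{lemm}

\subsection{Sobolev and isoperimetric inequalities}
As shown in \cite[Section 3.3]{CL}, the Michael--Simon inequality \cite{MS} and \eqref{e:stab} give, for compactly supported $f$,
\begin{equation}\label{e:sob}
\Big(\int_Mf^6\Big)^{1/3}\le C(\Lambda)\int_M|\nabla f|^2 .
\end{equation}
We also need the isoperimetric estimate of \cite[Section 3.1]{CL}, with a constant depending only on $\Lambda$.

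\begin{lemm}\label{l:iso}
Every compact smooth domain $\Omega\subset M$ satisfies $3|\Omega|\le(1+\pi\Lambda)\,|\partial\Omega|\max_{\partial\Omega}r$.
\end{lemm}

\begin{proof}
The function $\Phi-|\cdot|$ is convex and $1$-homogeneous. Subtract from $\Phi$ the linearization of this function at some $\nu_0\in S^3$; this does not change $\Psi$. Then $\Phi\ge1$ on $S^3$ and $D\Phi(\nu_0)=\nu_0$, so $|D\Phi|\le1+\pi\Lambda$. With $\xi=D\Phi(\nu)$, the field $Z=(\xi\cdot\nu)x-(x\cdot\nu)\xi$ is tangent to $M$ and $|Z|\le r|\xi|$. Its divergence is $3\Phi(\nu)-(x\cdot\nu)\tr(\Psi S)\ge3$. Integrate over $\Omega$.
\end{proof}

The same field shows that a complete $M$ is noncompact.

\subsection{Weighted geodesics}

\begin{lemm}\label{l:geo}
Let $v>0$ be a $C^2$ function on $M^3$ and let $0<\gamma\le2$. Let $c$ be a unit speed curve that minimizes $\int v^\gamma ds$ among nearby curves with the same endpoints. Put $T=c'$ and $\kappa=\nabla_TT$. For Lipschitz $\chi$ vanishing at the endpoints,
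\[
\int_c\Big(\Ric(T,T)-\gamma\frac{\Delta v}v+\frac{|\kappa|^2}\gamma\Big)\chi^2\le2\int_c(\chi')^2 .
\]
\end{lemm}

\begin{proof}
Let $\varphi=\gamma\log v$. The first variation gives $\kappa=(\nabla\varphi)^\perp$. The second variation along a normal field $Z$ is
\[
\int_ce^\varphi\big(|\nabla^\perp_TZ|^2-\operatorname{Rm}(Z,T,T,Z)-\bangle{\kappa,Z}^2+\nabla^2\varphi(Z,Z)\big)\ge0 .
\]
Sum over $Z=\psi e_1,\psi e_2$, where $e_1,e_2$ is a parallel orthonormal frame of the normal bundle of $c$ in $M$. Since $\varphi''=\nabla^2\varphi(T,T)+|\kappa|^2$, we get
\[
\int_ce^\varphi\big(2(\psi')^2+(\Delta\varphi-\varphi''-\Ric(T,T))\psi^2\big)\ge0 .
\]
Set $\psi=e^{-\varphi/2}\chi$ and integrate $\varphi''\chi^2$ by parts. The terms in $\varphi'\chi\chi'$ cancel, leaving
\[
\int_c2(\chi')^2+\big(\tfrac12(\varphi')^2+\Delta\varphi-\Ric(T,T)\big)\chi^2\ge0 .
\]
Finally, $\Delta\varphi=\gamma\Delta v/v-\gamma^{-1}((\varphi')^2+|\kappa|^2)$ and $\gamma^{-1}\ge\frac12$.
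\end{proof}

\section{One-endedness}\label{s:end}

For $\Lambda<3$, the next result can also be obtained from Lemma \ref{l:ric}(a) and the spectral splitting theorem of \cite{APX,CMMR}. We give a direct proof that includes the endpoint.

\begin{prop}\label{p:end}
If $\Lambda\le3$ and $M$ is complete, then $M$ has one end.
\end{prop}

\begin{proof}
We may assume $A\not\equiv0$. Let $W=\frac12\max\{0,-\lambda_{\min}(\Ric)\}$, which is locally Lipschitz, and let $q(f)=\int|\nabla f|^2-Wf^2$. Stability gives
\begin{equation}\label{e:q}
3q(f)\ge\int_M\bangle{(3\Id-\Psi)\nabla f,\nabla f}+(V-3W)f^2 ,
\end{equation}
and both terms are nonnegative by Lemma \ref{l:ric}(a). So there is $u>0$ with $\Delta u+Wu=0$, and $q(f)=\int u^2|\nabla(f/u)|^2$.

We claim that for each precompact open set $U\neq\emptyset$ there is $c_U>0$ with $q(f)\ge c_U\int_Uf^2$. Otherwise there are $f_j\in C_c^\infty(M)$ with $\int_Uf_j^2=1$ and $q(f_j)\to0$. By the Poincar\'e inequality on compact connected domains, a subsequence converges in $W^{1,2}_{\rm loc}$ to a nonzero multiple of $u$. Then \eqref{e:q} forces $V=3W$ and $\Psi\nabla u=3\nabla u$ everywhere. On the open set $\{A\ne0\}$, Lemma \ref{l:ric}(a) gives $\Psi=\Id$. There $\nabla u=0$, so $W=0$ and $V=0$. This contradicts $V\ge|A|^2$ and proves the claim.

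Suppose $K$ is compact and $M\setminus K$ has at least two unbounded components, one of which is $E_1$. Choose $\eta\in C_c^\infty(M)$, $\eta\ge0$, equal to $1$ within distance $1$ of $K$. By the claim there are $c_0>0$ and $v>0$ with $\Delta v+(W+c_0\eta)v=0$. Thus $\Ric(T,T)-2\Delta v/v\ge2c_0\eta$ for unit $T$.

Fix $p\in M$ and a large $R$. Minimize $\int v^2ds$ among curves in $\overline{B_M(p,R)}$ that join $\partial B_M(p,R)\cap E_1$ to $\partial B_M(p,R)\setminus E_1$. A minimizer meets $\partial B_M(p,R)$ only at its endpoints, since otherwise a subarc would do better. It passes through $K$, say at $s=0$, and has length at least $R/2$ on either side of that point. Lemma \ref{l:geo} with $\gamma=2$ and $\chi=(1-2|s|/R)_+$ gives $c_0\le8/R$. This fails for large $R$.
\end{proof}

\section{Volume estimates}\label{s:vol}

Let $\Lambda<6$, and suppose for now that the origin is not in the image of $M$. Put $\tilde g=r^{-2}g$ and $\lambda=1-\Lambda/8$.

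\begin{lemm}\label{l:conf}
There is a smooth function $\varphi$ on the interior of $M$ with
\begin{equation}\label{e:phi}
\tilde\Delta\varphi\le\tfrac12\Scal_{\tilde g}-\lambda-\tfrac2\Lambda|\tilde\nabla\varphi|^2_{\tilde g}.
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{e:stab} there is $v>0$ with $-\Lambda\Delta v=|A|^2v$. Let $\zeta=r^{-1/2}$ and $u=v/\zeta$. Since $\tilde g=\zeta^4g$,
\[
\frac{\tilde\Delta u}u=r^2\Big(\frac{\Delta v}v-\frac{\Delta\zeta}\zeta\Big),\qquad \Scal_{\tilde g}=r^2\Big(H^2-|A|^2-8\frac{\Delta\zeta}\zeta\Big).
\]
From $r\Delta r=3-|\nabla r|^2-rH\sigma$ we get $-r^2\Delta\zeta/\zeta=\frac14+\frac54\sigma^2-\frac12rH\sigma$. Hence
\[
-\Lambda\frac{\tilde\Delta u}u+\Scal_{\tilde g}=r^2H^2+(8-\Lambda)\big(\tfrac14+\tfrac54\sigma^2-\tfrac12rH\sigma\big)\ge2\lambda,
\]
because the quadratic form in $(rH,\sigma)$ is nonnegative for $0\le8-\Lambda\le20$. Take $\varphi=\frac\Lambda2\log u$.
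\end{proof}

\begin{lemm}\label{l:bubble}
Let $K\subset M$ be compact and connected. Suppose its closed $\tilde g$-neighborhood $N$ of radius $L=5\pi/\sqrt{6-\Lambda}$ is compact and disjoint from $\partial M$. Then there is a compact connected smooth domain $\Omega$, with $K\subset\Omega\subset N$, each of whose boundary components has $\tilde g$-area at most $8\pi/\lambda$.
\end{lemm}

\begin{proof}
All quantities in this proof refer to $\tilde g$. Let $\ell=\frac45L$ and $c=\frac{6-\Lambda}{8-\Lambda}$, so that $\pi/\ell=\sqrt{\lambda c/2}$. By smoothing and slightly rescaling and shifting the distance to $K$, we find a smooth $d$ with $|\nabla d|\le1$, $d<0$ on $K$, $d>\ell$ off the interior of $N$, and with $0,\frac\ell2,\ell$ as regular values. On $\{0<d<\ell\}$ let $h=\sqrt{\lambda/(2c)}\cot(\pi d/\ell)$. Then
\begin{equation}\label{e:h}
|\nabla h|\le\tfrac\lambda2+ch^2 .
\end{equation}
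Let $\Omega_0=\{d<\frac\ell2\}$. Minimize $\int_{\partial\Omega}e^\varphi-\int(\chi_\Omega-\chi_{\Omega_0})he^\varphi$ among Caccioppoli sets that agree with $\Omega_0$ outside a compact subset of $\{0<d<\ell\}$. Since $h\to\pm\infty$ at the two sides of this band, a minimizer exists and has smooth compact boundary \cite[Proposition 12]{CL:bubble}. Let $\Omega$ be the closure of its component containing $K$.

Let $\Sigma$ be a component of $\partial\Omega$, with outer normal $\mathbf n$. The first variation gives $H_\Sigma+\varphi_{\mathbf n}=h$, and the second gives
\[
\int_\Sigma e^\varphi\Big(|\nabla_\Sigma\psi|^2+\big(\nabla^2\varphi(\mathbf n,\mathbf n)-|A_\Sigma|^2-\Ric(\mathbf n,\mathbf n)-h_{\mathbf n}\big)\psi^2\Big)\ge0 .
\]
We have $\nabla^2\varphi(\mathbf n,\mathbf n)=\Delta\varphi-\Delta_\Sigma\varphi-H_\Sigma\varphi_{\mathbf n}$. By the Gauss equation,
\[
|A_\Sigma|^2+\Ric(\mathbf n,\mathbf n)\ge\tfrac12\Scal-K_\Sigma+\tfrac34H_\Sigma^2 .
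\]
Take $\psi=e^{-\varphi/2}$, and use \eqref{e:phi} and $\frac2\Lambda\ge\frac14$. This yields
\[
\int_\Sigma\lambda+\tfrac34H_\Sigma^2+H_\Sigma\varphi_{\mathbf n}+\tfrac2\Lambda\varphi_{\mathbf n}^2-|\nabla h|\le\int_\Sigma K_\Sigma\le4\pi .
\]
Moreover,
\[
\tfrac34H_\Sigma^2+H_\Sigma\varphi_{\mathbf n}+\tfrac2\Lambda\varphi_{\mathbf n}^2=ch^2+\frac{(\Lambda H_\Sigma+2(\Lambda-4)\varphi_{\mathbf n})^2}{4\Lambda(8-\Lambda)} .
\]
With \eqref{e:h} we conclude that $\frac\lambda2|\Sigma|\le4\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}(i) and (ii)]
The image of $M$ has measure zero. So, given $\eps>0$, we may place the origin off the image and within $\eps\rho$ of $x(p)$. Then $r\le\bar r:=\eps\rho+d_M(p,\cdot)$, so $\log\bar r$ is $1$-Lipschitz for $\tilde g$. For $K=\overline{B_M(p,\rho)}$ it follows that $r\le\bar r\le(1+\eps)e^L\rho$ on $N$. In particular, $N$ is compact.

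Take $\Omega$ from Lemma \ref{l:bubble} and add to it the bounded components of its complement. Now $M\setminus\Omega$ has $k\le E$ components. Consider the graph with a vertex for $\Omega$, a vertex for each of these components, and an edge for each of the $m$ components of $\partial\Omega$. There is a map from $M$ to this graph that is onto on first homology, so $m-k\le b_1(M)$. Therefore
\[
|\partial\Omega|_g\le\frac{8\pi}\lambda(b_1(M)+E)(1+\eps)^2e^{2L}\rho^2 .
\]
Apply Lemma \ref{l:iso} and let $\eps\to0$ to get (i).

If $\Lambda\le3$, Proposition \ref{p:end} applies to $M$ and to its universal cover. The cover has $b_1+E=1$, and its balls project onto the balls of $M$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
Let $K$ be a compact connected subset of $\{|x|<e^{-L}\}$. Move the origin slightly so that it is off the image. Since $\log r$ is $1$-Lipschitz for $\tilde g$, the set $N$ avoids $\partial M$ and $r<1$ on $N$. Take $\Omega$ from Lemma \ref{l:bubble} and add the complementary components that do not meet $\partial M$. As above, $\partial\Omega$ has at most $b_1(M)+E$ components. Lemma \ref{l:iso} gives $|K|\le V_1(b_1(M)+E)$. Each component of $\{|x|<e^{-L}\}$ is exhausted by such sets $K$.
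\end{proof}

\section{A chord-arc estimate}\label{s:chord}

\begin{lemm}\label{l:curve}
Let $c:[0,\ell]\to\RR^4$ be a smooth unit speed curve, let $k=|c''|$, and let $0<\theta<1$. Suppose that $\int k^2\chi^2\le4\theta\int(\chi')^2$ for all Lipschitz $\chi$ vanishing at the endpoints. Then
\[
\ell\le400(1-\theta)^{-2}|c(\ell)-c(0)| .
\]
\end{lemm}

\begin{proof}
Place the origin off the curve. Let $r=|c|$, $m=\max r$ and $\delta=\max\{r(0),r(\ell)\}$. Norms are in $L^2(0,\ell)$. Integrating by parts,
\[
\|\chi\|^2=\int\chi^2c'\cdot c'=-\int(2\chi\chi'c'+\chi^2c'')\cdot c\le4m\|\chi\|\|\chi'\| .
\]
The choice $\chi=\sin(\pi s/\ell)$ gives $\ell\le4\pi m$.

Since $c''\perp c'$, we have
\[
r''\ge\frac{1-(r')^2}r-k\sqrt{1-(r')^2}\ge-\frac{k^2r}4 .
\]
Suppose $m>2\delta$, and now let $\chi=(r-2\delta)_+$. It is supported in $[\delta,\ell-\delta]$, where $\chi_0=\min\{1,s/\delta,(\ell-s)/\delta\}$ equals $1$. By the hypothesis and Cauchy--Schwarz,
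\[
\|\chi'\|^2=-\int r''\chi\le\frac14\int k^2\chi(\chi+2\delta\chi_0)\le\theta\|\chi'\|^2+2\delta\|\chi'\|\sqrt{2/\delta}.
\]
Hence $\|\chi'\|^2\le8\delta(1-\theta)^{-2}$, and
\[
(m-2\delta)^2\le\tfrac\ell4\|\chi'\|^2\le8\pi m\delta(1-\theta)^{-2}.
\]
So $m\le(4+8\pi)(1-\theta)^{-2}\delta$, which also holds if $m\le2\delta$. Let the origin tend to $c(0)$, and note that $4\pi(4+8\pi)<400$.
\end{proof}

We will apply this to weighted geodesics. A metric $v^{2\gamma}g$ may be incomplete, so $v$ has to be chosen in such a way that minimizers exist.

\begin{proof}[Proof of Theorem \ref{t:global}(iii)]
We may assume $A\not\equiv0$. Fix $p\ne q$ and $\gamma\in(\sqrt{2\Lambda},2)$, and put $W=2\gamma^{-2}|A|^2$. By \eqref{e:stab},
\[
\int Wf^2\le\theta_0\int|\nabla f|^2,\qquad\theta_0=2\Lambda\gamma^{-2}<1 .
\]
For large $R$ choose a smooth connected domain $B_M(p,R)\subset\Omega\subset B_M(p,2R)$. Below, $C$ is independent of $R$. Part (ii) and \eqref{e:stab} give $\int_\Omega W\le CR$.

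By coercivity we can solve $-\Delta w-Ww=W$ in $\Omega$ with $w=0$ on $\partial\Omega$, and $w\ge0$. Testing with $w$,
\[
(1-\theta_0)\int_\Omega|\nabla w|^2\le\int_\Omega Ww\le CR^{1/2}\Big(\int_\Omega|\nabla w|^2\Big)^{1/2}.
\]
Thus $v=1+w$ satisfies $\Delta v+Wv=0$, $v\ge1$ and $\int_\Omega Wv^2\le CR$. Since $W>0$ on some fixed ball, Harnack's inequality gives $v\le CR^{1/2}$ along a fixed path from $p$ to $q$. This path has $\int v^\gamma ds\le CR^{\gamma/2}$, while every path from $p$ to $\partial\Omega$ has $\int v^\gamma ds\ge R$. As $\gamma<2$, for large $R$ there is a minimizer $c$ from $p$ to $q$ in the interior of $\Omega$.

Along $c$, Lemma \ref{l:ric}(b) gives
\[
\Ric(T,T)-\gamma\frac{\Delta v}v=\Ric(T,T)+\frac2\gamma|A|^2\ge\Big(\frac2\gamma-\frac12\Big)A(T,T)^2\ge\frac{A(T,T)^2}\gamma .
\]
The curvature $k$ of $c$ in $\RR^4$ satisfies $k^2=|\kappa|^2+A(T,T)^2$. By Lemma \ref{l:geo}, the hypothesis of Lemma \ref{l:curve} holds with $\theta=\gamma/2$. Hence $d_M(p,q)\le400(1-\gamma/2)^{-2}|x(p)-x(q)|$. Let $\gamma\to\sqrt{2\Lambda}$.

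It follows that $x$ is injective, and that the preimage of a Euclidean ball of radius $R$ has intrinsic diameter at most $2QR$. Together with (ii), this gives the remaining assertions.
\end{proof}

\section{A conformal deformation to the sphere}\label{s:gap}

In this section and the next, $\Lambda=\frac32$ and $M$ is complete. By Theorem \ref{t:global}, $M$ is properly embedded. After a translation and a dilation, $r>1$ on $M$. The extrinsic volume bound and \eqref{e:stab} give
\begin{equation}\label{e:growth}
\int_{\{r<R\}}(1+R^2V)\,d\mu\le CR^3\qquad\text{for all }R>0 .
\end{equation}
For $\tau>0$ let $\omega=2\tau/(\tau^2+r^2)$ and $\bar g=\omega^2g$. This is the metric induced on $M$ by an inverse stereographic projection into the unit sphere $S^4$. It has finite volume and is incomplete. We prove an estimate of Lichnerowicz type for it.

\begin{prop}\label{p:gap}
If $f$ is smooth and bounded and $\int_Mf\,d\bar\mu=0$, then
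\[
\frac{17}{24}\int_Mf^2\,d\bar\mu\le\int_M|\bar\nabla f|^2_{\bar g}\,d\bar\mu .
\]
\end{prop}

\begin{proof}
\emph{Step 1: curvature.} Let $\bar A,\bar H$ refer to $M\subset S^4$. The Gauss equations read $\Scal_{\bar g}=6+\frac23\bar H^2-|\bar A^\circ|^2$ and $\Scal_g=\frac23H^2-|A^\circ|^2$, and $|\bar A^\circ|^2=\omega^{-2}|A^\circ|^2$. For compactly supported $\psi$ put $\psi_1=\omega^{1/2}\psi$. The covariance of the conformal Laplacian and \eqref{e:stab} give
\[
\int\Big(|\bar\nabla\psi|^2+\big(\tfrac34+\tfrac1{12}\bar H^2\big)\psi^2\Big)d\bar\mu=\int\Big(|\nabla\psi_1|^2+\tfrac1{12}H^2\psi_1^2\Big)d\mu\ge\frac23\int|\bar A^\circ|^2\psi^2d\bar\mu .
\]
For the rest of the proof all intrinsic quantities refer to $\bar g$. With $W=\frac56|\bar A^\circ|^2-\frac5{48}\bar H^2$, we have shown that
\begin{equation}\label{e:W}
\int W\psi^2\le\frac54\int|\nabla\psi|^2+\frac{15}{16}\int\psi^2 .
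\end{equation}
If $t$ is an eigenvalue of $\bar A^\circ$, then $|\bar A^\circ|^2\ge\frac32t^2$, and the corresponding eigenvalue of $\Ric$ is $2+\frac29\bar H^2+\frac13\bar Ht-t^2$. Its sum with $W$ is therefore at least $2+(\frac13\bar H+\frac12t)^2+\frac1{144}\bar H^2$. Hence
\begin{equation}\label{e:ricbar}
\Ric\ge(2-W)\bar g .
\end{equation}

\emph{Step 2: cutoffs.} Let $\eta_j$ be the Lipschitz function that equals $1$ for $r\le2^j$, equals $0$ for $r\ge4^j$, and is affine in $\log r$ in between. Then $|\nabla\eta_j|\le Cr/j$, where constants may depend on $\tau$. By \eqref{e:growth}, the annulus $\{R<r<2R\}$ has volume at most $CR^{-3}$. So $\int|\nabla\eta_j|^2\to0$, and bounded smooth functions of finite energy lie in $W_0^{1,2}$, the closure of $C_c^\infty(M)$.

Let $P$ be the Friedrichs extension of $-\Delta$ on $C_c^\infty(M)$. For $h\in C_c^\infty(M)$ let $f=(1+P)^{-1}h$ and $w=|\nabla f|$. By the maximum principle $f$ is bounded. So both $f$ and $\Delta f=f-h$ are smooth, bounded and in $W_0^{1,2}$. In particular, $\int\bangle{\nabla f,\nabla\Delta f}=-\int(\Delta f)^2$. On $\{R<r<2R\}$, Caccioppoli's inequality gives $\int w^2\le CR^{-1}$, and hence $\int w\le CR^{-2}$. Therefore
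\begin{equation}\label{e:cut}
\int w|\nabla\eta_j|^2\le C/j\to0 .
\end{equation}

\emph{Step 3: a truncated Bochner formula.} Since \eqref{e:cut} controls $w$ and not $w^2$, we truncate. For $k>0$ let $G=\min\{1,k/w\}$, so that $Gw^2\le kw$. Write $\eta=\eta_j$ and $\psi=\eta w\sqrt G$. Multiply Bochner's formula by $\eta^2G$, integrate by parts and use \eqref{e:ricbar}:
\[
\int\eta^2G\Big(|\nabla^2f|^2-\mathbf 1_{\{w>k\}}|\nabla w|^2+2w^2+\bangle{\nabla f,\nabla\Delta f}\Big)+2\int\eta Gw\bangle{\nabla w,\nabla\eta}\le\int W\psi^2 .
\]
Almost everywhere, $|\nabla(w\sqrt G)|^2$ equals $G|\nabla w|^2$ on $\{w\le k\}$ and $\frac14G|\nabla w|^2$ on $\{w>k\}$. By \eqref{e:W} and Young's inequality, for small $\eps>0$,
\[
\int\eta^2G\Big(\tfrac{17}{16}w^2+\bangle{\nabla f,\nabla\Delta f}\Big)\le\int\eta^2G\big(\beta|\nabla w|^2-|\nabla^2f|^2\big)+C_\eps k\int w|\nabla\eta|^2 ,
\]
where $\beta=\frac54+\eps$ on $\{w\le k\}$ and $\beta=\frac{21}{16}+\eps$ on $\{w>k\}$. In both cases $\beta<\frac32$. So Lemma \ref{l:kato} bounds $\beta|\nabla w|^2-|\nabla^2f|^2$ by $\frac{\beta-1}{3-2\beta}(\Delta f)^2$, and this coefficient is $\frac12$ at $\beta=\frac54$. Let $j\to\infty$, then $k\to\infty$, then $\eps\to0$. By \eqref{e:cut} and dominated convergence,
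\[
\frac{17}{16}\int|\nabla f|^2\le\frac32\int(\Delta f)^2 .
\]
The functions $f=(1+P)^{-1}h$ are dense in the domain of $P$ for the graph norm. Hence $P^2\ge\frac{17}{24}P$, and $P$ has no spectrum in $(0,\frac{17}{24})$. As $M$ is connected, the kernel of $P$ consists of the constants. The proposition follows.
\end{proof}

\section{Flatness}\label{s:flat}

We return to the metric $g$, and write
\[
\av F=\int_{\{r<R\}}F\,r^{-3}\,d\mu .
\]
The symbol $O(1)$ denotes a quantity bounded independently of $R$. By \eqref{e:growth},
\begin{equation}\label{e:dyadic}
\sup_{s>0}\int_{\{s<r<2s\}}(1+r^2V)\,r^{-3}\,d\mu<\infty .
\end{equation}

\subsection{The mean normal}
Define
\[
J=r^3\Div(r^{-3}x^T)=3\sigma^2-rH\sigma\ge-\tfrac1{12}r^2H^2 ,
\]
\[
m(s)=\int_{\{r<s\}}Jr^{-3},\qquad b(s)=\int_{\{r<s\}}(J\nu+Sx^T)r^{-3}.
\]
The set $\{\nabla r=0\}$ has measure zero. Indeed, at a density point of it we would have $0=\nabla x^T=\Id-(x\cdot\nu)S$, contrary to $\tr(\Psi S)=0$. By the coarea formula, $m$ and $b$ are thus locally absolutely continuous. At regular values $s$, the divergence theorem gives
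\[
m(s)=s^{-2}\int_{\{r=s\}}|\nabla r|,\qquad b(s)=s^{-2}\int_{\{r=s\}}|\nabla r|\,\nu .
\]
So $|b|\le m$. Put $a=b/m$, with $a=0$ where $m=0$. Then $|a|\le1$, and $a(s)$ minimizes $\int_{\{r=s\}}|\nabla r||\nu-a|^2$ among constant vectors. On $M$, we write $a$ for $a(r)$.

By \eqref{e:dyadic} and the coarea formula, $\int_R^{2R}m(s)\,ds/s$ is bounded. From now on $R$ runs through a sequence tending to infinity along which $\av J=m(R)=O(1)$. In particular,
\begin{equation}\label{e:J}
\av{|J|}\le\tfrac16\av{r^2H^2}+O(1).
\end{equation}
The function $m|a|^2=|b|^2/m$ is a Lipschitz function of $(m,b)$ on the cone $|b|\le m$. So it is locally absolutely continuous, with derivative $2a\cdot b'-|a|^2m'$ almost everywhere. Integrating,
\[
m(R)|a(R)|^2=2\av{A(a^T,x^T)}+\av{J(1-|\nu-a|^2)} .
\]
Since $|\nu-a|^2\le4$, we obtain
\begin{equation}\label{e:radial}
-\av{A(a^T,x^T)}\le\tfrac16\av{r^2H^2}+O(1).
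\end{equation}

\subsection{A Poincar\'e inequality on the level sets of $r$}

\begin{lemm}\label{l:poinc}
$\displaystyle\av{|\nabla r|^2|\nu-a|^2}\le\tfrac{100}{39}\av{r^2(|A|^2+\tfrac15H^2)}+O(1)$.
\end{lemm}

\begin{proof}
Let $\alpha=\frac3{10}$, so that $\alpha(\alpha+2)<\frac{17}{24}$ and $\alpha(\alpha+1)=\frac{39}{100}$. Put $t=\log(r/\tau)$ and $z=r\omega=1/\cosh t$. Choose the constant vector $a_\tau$ so that $z^\alpha(\nu-a_\tau)$ has $\bar\mu$-mean zero. Then $|a_\tau|\le1$. Apply Proposition \ref{p:gap} to each component and integrate by parts:
\[
\alpha(\alpha+2)\int z^{3+2\alpha}|\nu-a_\tau|^2r^{-3}\le\int z^{1+2\alpha}|A|^2r^{-1}-\int z^\alpha\Div(\omega\nabla z^\alpha)|\nu-a_\tau|^2 .
\]
There is no term at infinity, by \eqref{e:dyadic} and because $z=O(r^{-1})$. Now $\omega\nabla z^\alpha=-\alpha z^{1+\alpha}(\tanh t)\,r^{-3}x^T$, so
\[
\Div(\omega\nabla z^\alpha)=r^{-3}z^{1+\alpha}\Big(\big(\alpha(\alpha+1)-\alpha(\alpha+2)z^2\big)|\nabla r|^2-\alpha J\tanh t\Big).
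\]
Use $|\nabla r|\le1$, $|\nu-a_\tau|\le2$, and the minimizing property of $a$ on each level set. We get
\[
\alpha(\alpha+1)\int z^{1+2\alpha}|\nabla r|^2|\nu-a|^2r^{-3}\le\int z^{1+2\alpha}\big(r^2|A|^2+4\alpha|J|\big)r^{-3}.
\]
Integrate this against $d\tau/\tau$ over $(1,R)$. With $c_0=\int_\RR(\cosh t)^{-1-2\alpha}dt$, we have for $r>1$
\[
\int_1^Rz^{1+2\alpha}\frac{d\tau}\tau=c_0\mathbf 1_{\{r<R\}}+O\big(r^{-1}+\min\{r/R,R/r\}\big).
\]
By \eqref{e:dyadic}, the error contributes $O(1)$ to both sides. Finally apply \eqref{e:J}, noting that $4\alpha/6=\frac15$.
\end{proof}

\subsection{An improved stability inequality}

\begin{lemm}\label{l:stab}
$\displaystyle\av{r^2V}\le\tfrac\Lambda4\av{|\nabla r|^2(1-\nu\cdot a)^2}-\av{\bangle{\Psi Sa^T,x^T}}+O(1)$.
\end{lemm}

\begin{proof}
Let $\varphi(r)\in\RR$ and $Y(r)\in\RR^4$ be Lipschitz on $[1,\infty)$ and zero for $r\ge R$. For a vector $Z$ write $B(Z)=\bangle{\Psi SZ^T,\nabla r}$. The function $f=\varphi-\nu\cdot Y$ has compact support, and
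\[
\nabla f=(\varphi'-\nu\cdot Y')\nabla r-SY^T,\qquad f^2=\varphi^2-(2\varphi-\nu\cdot Y)\,\nu\cdot Y .
\]
Testing $\cL\nu=0$ against $(2\varphi-\nu\cdot Y)Y$ gives
\[
\int V(2\varphi-\nu\cdot Y)\,\nu\cdot Y=\int(2\varphi'-\nu\cdot Y')B(Y)-\bangle{\Psi SY^T,SY^T}+(2\varphi-\nu\cdot Y)B(Y').
\]
Combining these identities,
\begin{align*}
\cQ(f)={}&\int\bangle{\Psi\nabla r,\nabla r}(\varphi'-\nu\cdot Y')^2-V\varphi^2+2\varphi B(Y')\\
&+\int(\nu\cdot Y')B(Y)-(\nu\cdot Y)B(Y').
\end{align*}
The last integrand is $\sum_{i,k}Y_i'Y_k\bangle{\nu_i\Psi\nabla\nu_k-\nu_k\Psi\nabla\nu_i,\nabla r}$. By \eqref{e:jacobi}, each field $\nu_i\Psi\nabla\nu_k-\nu_k\Psi\nabla\nu_i$ is divergence free. Its flux through a regular level set $\{r=s\}$ is zero, since $\{r\le s\}$ is compact. So the last integral vanishes by the coarea formula.

Only $Y'$ now appears. Take $\varphi=(r^{-1/2}-R^{-1/2})_+$ and $Y(r)=-\int_r^\infty\varphi'(s)a(s)\,ds$. Then $Y'=\varphi'a$, and $\cQ(f)\ge0$ gives
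\[
\int V\varphi^2\le\int\Lambda|\nabla r|^2(\varphi')^2(1-\nu\cdot a)^2+2\varphi\varphi'B(a).
\]
On $\{r<R\}$ we have $\varphi'=-\frac12r^{-3/2}$ and $\varphi=r^{-1/2}(1-\sqrt{r/R})$. By \eqref{e:dyadic}, the terms containing $\sqrt{r/R}$ contribute $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flat}]
\emph{Step 1: $\int_MV/r<\infty$.} For $t\in[1,\Lambda]$ we have $|t-\sqrt\Lambda|\le(\sqrt\Lambda-1)\sqrt t$. Also $|\Psi^{1/2}Sa^T|^2\le V|a^T|^2$. Hence
\begin{align*}
|\bangle{(\Psi-\sqrt\Lambda\Id)Sa^T,x^T}|&\le(\sqrt\Lambda-1)\,r\sqrt V\,|a^T||\nabla r|\\
&\le\tfrac\Lambda4|\nabla r|^2|a^T|^2+(1-\Lambda^{-1/2})^2r^2V .
\end{align*}
Insert this and \eqref{e:radial} in Lemma \ref{l:stab}. Since $(1-\nu\cdot a)^2+|a^T|^2=|\nu-a|^2$ and $\Lambda=\frac32$, we find
\begin{align*}
\Big(1-\big(1-\sqrt{2/3}\big)^2\Big)\av{r^2V}&\le\tfrac38\av{|\nabla r|^2|\nu-a|^2}+\tfrac14\av{r^2H^2}+O(1)\\
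&\le\tfrac{25}{26}\av{r^2(|A|^2+\tfrac23H^2)}+O(1).
\end{align*}
In the first line we used $\sqrt\Lambda/6<\frac14$. In the second we used Lemma \ref{l:poinc} and $\frac5{26}+\frac14<\frac{25}{26}\cdot\frac23$. By \eqref{e:H}, $|A|^2+\frac23H^2\le V$. Since $(1-\sqrt{2/3})^2<0.034<\frac1{26}$, it follows that $\av{r^2V}=O(1)$. Let $R\to\infty$.

\emph{Step 2: the tilt is small on average.} We have $\omega\le1/r$, and $\omega\to0$ pointwise as $\tau\to\infty$. So $\int|A|^2\omega\,d\mu\to0$ by Step 1. Apply Proposition \ref{p:gap} to $\nu$ minus its $\bar\mu$-mean, and let $e_\tau$ be a unit vector nearest to that mean. Since $\omega\ge1/\tau$ on $\{r<\tau\}$,
\begin{equation}\label{e:small}
\tau^{-3}\int_{\{r<\tau\}}|\nu-e_\tau|^2\le C\int_M|A|^2\omega\to0 .
\end{equation}

\emph{Step 3: the tilt is uniformly small.} Let $f=1-\nu\cdot e_\tau=\frac12|\nu-e_\tau|^2$. For $0\le k\le\frac12$ let $f_k=(f-k)_+$. By \eqref{e:jacobi}, $\cL(f-k)=(1-k)V$. For a cutoff $\eta$ we therefore have
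\[
0\le\cQ(\eta f_k)=\int f_k^2\bangle{\Psi\nabla\eta,\nabla\eta}-(1-k)Vf_k\eta^2 .
\]
As $|\nabla f|^2\le V$, it follows for $k<l\le\frac12$ that
\[
\int\eta^2|\nabla f_l|^2\le\frac3{l-k}\int f_k^2|\nabla\eta|^2 .
\]
Fix $\delta\in(0,\frac12)$. Put $k_i=\delta(1-2^{-i})$, $\tau_i=\frac\tau2(1+2^{-i})$ and $y_i=\tau^{-3}\int_{\{r<\tau_i\}}f_{k_i}^2$. Take $\eta$ equal to $1$ on $\{r<\tau_{i+1}\}$ and $0$ on $\{r\ge\tau_i\}$, with $|\nabla\eta|\le2^{i+2}/\tau$. The last inequality and \eqref{e:sob} give $\|\eta f_{k_{i+1}}\|_{L^6}^2\le C_\delta8^i\tau y_i$. Also $|\{f>k_{i+1},\,r<\tau_i\}|\le C_\delta4^i\tau^3y_i$. By H\"older's inequality,
\[
y_{i+1}\le C_\delta\,32^i\,y_i^{5/3},
\]
with $C_\delta$ independent of $\tau$. By \eqref{e:small}, $y_0\to0$ as $\tau\to\infty$. So for large $\tau$ we have $y_i\to0$, that is, $f\le\delta$ on $\{r<\tau/2\}$. Hence the oscillation of $\nu$ on $M$ is at most $2\sqrt{2\delta}$. Since $\delta$ is arbitrary, $\nu$ is constant, and $M$ is a hyperplane.
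\end{proof}

\section{Higher dimensions}\label{s:high}

Pinching alone gives no Schauder estimates, so we blow up at the scale where $\nu$ oscillates rather than at the curvature scale.

\begin{proof}[Proof of Theorem \ref{t:high}]
Let $\delta=\delta(n)>0$ be small and suppose $\Lambda\le1+\delta$. For $q\in M$ let $s(q)\in(0,\infty]$ be the intrinsic distance from $q$ to $\{|\nu-\nu(q)|\ge\delta\}$. For finite $s\le s(q)$, a neighborhood of $q$ is the graph of a function $u$ over the disc $D_{s/2}\subset T_qM$, with $u(0)=0$ and $|Du|\le2\delta$. By \eqref{e:H}, its Euclidean Laplacian satisfies $|\Delta u|\le C(n)\delta|D^2u|$. Apply the Calder\'on--Zygmund inequality in $L^{2n}$ to $u$ times a cutoff. For small $\delta$ the term in $D^2u$ is absorbed. With Morrey's inequality we get
\begin{equation}\label{e:cz}
[Du]_{C^{1/2}(D_{s/4})}+\|D^2u\|_{L^{2n}(D_{s/4})}\le C(n)s^{-1/2}.
\end{equation}
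In particular, if $s(q)=\infty$ for some $q$, then $M$ is flat.

Suppose the theorem fails. Then there are complete non-flat $\Phi_j$-stable immersions $M_j$ with $\Lambda_j\to1$. On $M_j$ the function $s$ is finite and locally bounded away from zero. So there is $q_j$ with $s\ge\frac12s(q_j)$ on $B_{M_j}(q_j,js(q_j))$. Otherwise, moving repeatedly to a point that violates this would produce a Cauchy sequence along which $s\to0$. Translate and rescale so that $x(q_j)=0$ and $s(q_j)=1$.

Now \eqref{e:cz} holds with $s=\frac12$ at every point of $B_{M_j}(q_j,j)$. Patch these local graphs together in the usual way (cf.\ \cite{Langer,Breuning}). A subsequence of $(M_j,q_j)$ then converges, in the pointed $C^1$ sense, to a complete, connected, two-sided immersion $M_\infty$, and the local graphs converge weakly in $W^{2,2n}$. By \eqref{e:H} and \eqref{e:cz}, the mean curvatures tend to zero locally in $L^{2n}$. Thus $M_\infty$ is locally a $C^{1,1/2}$ weak solution of the minimal surface equation, so it is smooth and minimal.

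The induced metrics converge locally uniformly, and $\int|A|^2f^2=\int|\nabla\nu|^2f^2$ is lower semicontinuous under this convergence. So \eqref{e:stab} passes to the limit with $\Lambda=1$. A complete, two-sided, stable minimal immersion in $\RR^{n+1}$, $2\le n\le6$, is a hyperplane \cite{dCP,FCS,Pog,CL:R4,CLMS,Mazet,HLW:R7}. Hence the normal of $M_\infty$ is constant. But each $M_j$ has a point at distance $1$ from $q_j$ where $|\nu-\nu(q_j)|=\delta$. This contradicts the $C^1$ convergence.
\end{proof}

\section{An example with quartic growth}\label{s:example}

We prove Theorem \ref{t:example}. It is enough to treat $\Lambda>9$ close to $9$. We first fix such a $\Lambda$ and then a small $\eps>0$. The strict numerical inequalities below are computed at $(\Lambda,\eps)=(9,0)$ and persist by continuity.

\subsection{The integrand}
Define $\theta_1<\theta_0$ in $(0,\frac\pi2)$ by $\sin\theta_1=\frac{31}{48}$ and $\sin\theta_0=\frac23$. Choose a smooth $\varrho:[0,\frac\pi2]\to[1,\Lambda]$ with $\varrho=\Lambda$ on $[\theta_1+\eps,\theta_0]$ and $\varrho=1$ outside $(\theta_1,\theta_0+\eps)$. Let
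\[
X(\theta)=\int_\theta^{\pi/2}\varrho(t)\sin t\,dt,\qquad Y(\theta)=\int_0^\theta\varrho(t)\cos t\,dt .
\]
For $(\xi,\xi')\in\RR^2\times\RR^2$ with $\tan\theta=|\xi'|/|\xi|$, set $\Phi=X(\theta)|\xi|+Y(\theta)|\xi'|$. Near $\theta=0$ this is the Euclidean norm plus a multiple of $|\xi|$, and similarly near $\theta=\frac\pi2$. So $\Phi$ is smooth away from the origin, positive and even. Its gradient is $(X\xi/|\xi|,Y\xi'/|\xi'|)$. On $S^3$ the tangential eigenvalues of $D^2\Phi$ are therefore $\varrho$, $X/\cos\theta$ and $Y/\sin\theta$. The last two are averages of $\varrho$, so $\Phi$ is $\Lambda$-pinched.

\subsection{The profile curve}
Consider $M_0=\{(\xi,\xi'):|\xi|=u(|\xi'|)\}$. Write $y=|\xi'|$ and $m=u'(y)=\tan\theta$. For the normal $(\cos\theta\,\xi/|\xi|,-\sin\theta\,\xi'/|\xi'|)$, the principal curvatures are $-\theta'\cos\theta$, $\cos\theta/u$ and $-\sin\theta/y$. So $\tr(\Psi S)=0$ reads
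\[
(yY)'=yX/u .
\]
Regard $X$ and $m$ as functions of $Y$. Then $dX/dY=-m$ and $dm/dY=\kappa:=(1+m^2)^{3/2}/\varrho$. The contraction principle, applied to the integrated equation, gives a solution near $y=0$ with $u(0)=1$ and $Y=\frac12X(0)y+o(y)$. The hypersurface is a $C^{1,1}$ weak solution across $y=0$, hence smooth there.

Put $s=u/y$ and $F=X-sY$, and let a dot denote $y\,d/dy$. Then
\begin{equation}\label{e:ode}
\dot s=m-s,\qquad\dot Y=F/s,\qquad\dot F=-(1+m/s)F+(s-m)Y .
\end{equation}

\begin{lemm}\label{l:ode}
The solution exists for all $y>0$, the slope $m$ is positive and increasing, and $s>m$.
\end{lemm}

\begin{proof}
As $y\to0$ we have $s\to\infty$ and $F\to\frac12X(0)>0$. By \eqref{e:ode}, $F$ stays positive and $Y$ increases up to and including the first time at which $s=m$, if there is one. We work on this interval. On it $X-mY\ge F>0$. At $\theta_0$ we have
\begin{equation}\label{e:values}
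m=\frac2{\sqrt5},\qquad X=\frac{\sqrt5}3+O(\eps),\qquad Y=\frac{31+\Lambda}{48}+O(\eps),
\end{equation}
so $X-mY<0$ there. Hence $\theta<\theta_0$, and the slope stays bounded. It remains to show that $s=m$ never occurs. Put
\[
T=\frac53,\qquad B=\frac{X+Tm}{Y+T},
\]
and note that $B>m$ whenever $X>mY$.

\emph{The range $\theta\le\theta_1$.} Here $Y=\sin\theta$ and $X=\cos\theta+d$ for a constant $d$. At $(\Lambda,\eps)=(9,0)$, $d=8(\cos\theta_1-\cos\theta_0)=0.1449\ldots$. Let $z=\sec\theta$, $P=sY$ and $p=\frac14(1+2d+z)$. From \eqref{e:ode}, $\dot P=z+d-2P$ and $\dot z=(z^2-1)(1+dz-zP)/P$. Therefore
\[
\dot P-\dot p=\Big(-2+\frac{(z^2-1)(1+dz)}{4Pp}\Big)(P-p)+\frac{(z-1)^2(z+2)(z+1-2d)}{16p}.
\]
The last term is nonnegative. As $y\to0$, the coefficient of $P-p$ tends to $-2$, and $P-p\to0$. Integrating gives $P\ge p$. Since $p>0.57$ and $mY<0.55$ in this range, we get $s>m$. At $\theta_1$ we get $s\ge p/Y>1.006$.

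\emph{The range $\theta_1\le\theta\le\theta_1+\eps$.} Here $B<1.003$. While $1\le s\le1.01$ we have $F>0.2$, and so $|ds/dY|=s(s-m)/F<1$. Since $Y$ changes by at most $\Lambda\eps$, we get $s>1.003>B$.

\emph{The range $\theta_1+\eps\le\theta<\theta_0$.} We claim that $D:=Tm-T^2\kappa-BY$ is positive on $[\theta_1+\eps,\theta_0]$. By \eqref{e:values},
\[
D(\theta_0)=\frac{\sqrt5\,(\Lambda-9)(111-\Lambda)}{3\Lambda(111+\Lambda)}+O(\eps)>0 .
\]
Moreover,
\[
\frac{dD}{dY}=T\kappa\Big(1-\frac{3T}\Lambda m\sqrt{1+m^2}\Big)-\frac{TB+Y(T\kappa-m)}{Y+T}.
\]
At $(\Lambda,\eps)=(9,0)$ we have $m\ge0.84$, $\kappa\le0.27$, $Y\le T/2$ and $B\ge m$ on this interval. So the first term is at most $0.18$, and the subtracted term is at least $m/3\ge0.28$. Thus $D$ is decreasing, which proves the claim.

Now $(Y+T)(s-B)=T(s-m)-F$ is positive at $\theta_1+\eps$. At a first zero we would have $s-m=F/T>0$. By \eqref{e:ode}, its derivative there would be $(s-m)D/s>0$, which is impossible. Hence $s>B>m$ throughout.
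\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
By Lemma \ref{l:ode}, $M_0$ is complete, stationary and diffeomorphic to $S^1\times\RR^2$. The Jacobi field $x\cdot\nu=(u-ym)\cos\theta$ is positive. So the universal cover
\[
M=\RR\times\RR^2\ni(t,\xi')\longmapsto\big(u(|\xi'|)\cos t,\ u(|\xi'|)\sin t,\ \xi'\big)
\]
is complete and $\Phi$-stable. In polar coordinates $(y,\phi)$ for $\xi'$, its metric is
\[
u^2dt^2+(1+m^2)\,dy^2+y^2d\phi^2 .
\]
Since $u(0)=1$ and $m<1$, each point with $|t|\le\rho$ and $y\le\rho$ lies within distance $3\rho$ of $p=(0,0)$: move along the axis $y=0$ and then outward. Also $u\ge c_1y$ for some $c_1>0$, because $m$ is positive and increasing. Therefore
\[
|B_M(p,3\rho)|\ge4\pi\rho\int_0^\rho uy\,dy\ge\tfrac{4\pi}3c_1\rho^4 .\qedhere
\]
\end{proof}

\appendix
\section{Pointwise inequalities}\label{app}

\begin{proof}[Proof of Lemma \ref{l:ric}]
Let $e_i$ be principal directions with curvatures $k_i$, and let $a_i=\bangle{\Psi e_i,e_i}\ge1$. Then $\sum a_ik_i=0$ and $V=\sum a_ik_i^2$. The Ricci tensor is diagonal in this frame. By symmetry it is enough to consider $\Ric_{33}=k_3(k_1+k_2)$.

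For (a), we may assume $k_3=-m<0<s=k_1+k_2$, and we must show $V\ge\frac32ms$. If $k_1k_2<0$, then $V\ge s^2+m^2\ge2ms$. If $k_1,k_2\ge0$, then $a_3m=a_1k_1+a_2k_2\ge s$, so
\[
V\ge\tfrac12s^2+m\max\{m,s\}\ge\tfrac32ms .
\]
The last step is clear for $m\le s$, and for $m\ge s$ the difference is $(m-s)(m-\frac s2)$. Equality forces $m=s$, $k_1=k_2$ and $a_1=a_2=a_3=1$. Then $\Psi-\Id$ is nonnegative and trace free, so it vanishes.

For (b), note that
\[
\Ric_{33}+|A|^2-\tfrac12k_3^2=(k_1+\tfrac12k_3)^2+(k_2+\tfrac12k_3)^2\ge0 .
\]
Hence $\Ric(T,T)+|A|^2\ge\frac12|ST|^2\ge\frac12A(T,T)^2$.
\end{proof}

\begin{lemm}\label{l:kato}
Let $f$ be a smooth function on a Riemannian $3$-manifold, $w=|\nabla f|$, and $1\le\beta<\frac32$. Almost everywhere,
\[
\beta|\nabla w|^2-|\nabla^2f|^2\le\frac{\beta-1}{3-2\beta}(\Delta f)^2 .
\]
\end{lemm}

\begin{proof}
Almost everywhere on $\{w=0\}$ we have $\nabla w=0$. Elsewhere take an orthonormal frame with $e_1=\nabla f/w$. Then $|\nabla w|^2=f_{11}^2+f_{12}^2+f_{13}^2$ and
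\[
|\nabla^2f|^2\ge f_{11}^2+2f_{12}^2+2f_{13}^2+\tfrac12(\Delta f-f_{11})^2 .
\]
So the left side of the claimed inequality is at most $-(\frac32-\beta)f_{11}^2+f_{11}\Delta f-\frac12(\Delta f)^2$. Maximize over $f_{11}$.
\end{proof}

\end{document}
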